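# Asymptotic stability in $L^2$ of solitons and multi-solitons of the fractional KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solitons of $u_t=\partial_x(D^\alpha u-u^2)$, and ordered well-separated sums of them, are orbitally and asymptotically stable under perturbations that are small only in $L^2$. The result holds for $\alpha_*<\alpha<2$, where $\alpha_*\approx0.774$. This range contains all the equations between Benjamin–Ono and KdV, and every $\alpha<2$ for which global well-posedness in the energy space is known. The proof uses a corrected virial functional written in a smoothing variable adapted to the soliton. It uses no integrability, explicit soliton formula, spectral assumption or numerics.

## 1. Introduction

Let $D^\alpha$ be the Fourier multiplier $|\xi|^\alpha$. The fractional KdV equation, also called the dispersion generalized Benjamin–Ono equation, is
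$$\partial_tu=\partial_x(D^\alpha u-u^2),\qquad u(t,x)\in\mathbb R,\quad x\in\mathbb R. \tag{1.1}$$
It is $L^2$-subcritical for $\alpha>1/2$. Its solitons are $Q_c(x-ct)$, where $Q_c(x)=cQ(c^{1/\alpha}x)$ and $Q$ is the ground state of
$$D^\alpha Q+Q=Q^2 .$$

### Previous results

Asymptotic stability is known in the two integrable cases.

* **KdV ($\alpha=2$).** It was proved by Pego–Weinstein [PW] in weighted spaces, by Martel–Merle [MM] in $H^1$, and by Martel–Merle–Tsai [MMT] for sums of solitons. For $L^2$ perturbations see Merle–Vega [MV], Alejo–Muñoz–Vega [AMV] and Mizumachi–Tzvetkov [MT].
* **Benjamin–Ono ($\alpha=1$).** Kenig–Martel [KM] proved it for solitons and multi-solitons in $H^{1/2}$, using the explicit soliton. Badreddine–Killip–Vişan [BKV] recently reached $L^2$, using complete integrability.

For other $\alpha$, neither an integrable structure nor a formula for $Q$ is known. Frank–Lenzmann [FL] proved that $Q$ is unique and nondegenerate. One soliton is orbitally stable in the energy space $H^{\alpha/2}$ for $\alpha>1/2$, conditionally on well-posedness [W, LPS, A]. Eychenne [E] constructed solutions that converge to sums of solitons. Kenig–Martel–Robbiano [KMR] obtained a rigidity theorem for the equation with $L^2$-critical nonlinearity, for $\alpha$ near $2$, by perturbation.

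To my knowledge, neither asymptotic stability nor orbital stability in $L^2$ was known for (1.1) for any $\alpha\in(1/2,2)\setminus\{1\}$.

### Results

Let $\alpha_*\in(0.77,0.78)$ be the unique positive root of $2\alpha^3+4\alpha^2-3\alpha-1$.

Call $u\in C([0,\infty);L^2)$ an *admissible solution* if, on every bounded interval $[0,t_1]$, it is a limit in $C([0,t_1];L^2)$ of solutions in $C([0,t_1];H^\infty)$. Equation (1.1) is globally well-posed, and its solutions are admissible, for data

* in $L^2$, if $1\le\alpha<2$ [IK, HIKK];
* in $H^s$ with $s>1-3\alpha/4$, if $2/3<\alpha<1$ [MPV]. This includes the energy space when $\alpha>4/5$.

**Theorem 1.** *Let $\alpha_*<\alpha<2$, $N\ge1$ and $0<c_1^0<\dots<c_N^0$. There exist $\nu_0,C>0$ with the following property. Let $x_1<\dots<x_N$ and $\ell=\min_j(x_{j+1}-x_j)$, with $\ell=\infty$ if $N=1$. Let $u$ be an admissible solution with*
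$$\nu:=\Big\|u(0)-\sum_jQ_{c_j^0}(\cdot-x_j)\Big\|_{L^2}+\ell^{-\alpha}<\nu_0 .$$
*Then there are $C^1$ functions $c_j(t),\rho_j(t)$ such that $\eta=u-\sum_jQ_{c_j}(\cdot-\rho_j)$ satisfies the following.*

*(i) For all $t\ge0$,*
$$\|\eta(t)\|_{L^2}+\sum_j\big(|c_j(t)-c_j^0|+|\dot\rho_j(t)-c_j^0|\big)\le C\nu .$$

*(ii) The local energy is integrable in time:*
$$\sum_j\int_0^\infty\big\|\langle x-\rho_j(t)\rangle^{-3/4}\eta(t)\big\|_{H^{\alpha/2}}^2\,dt\le C\nu^2 .$$

*(iii) As $t\to\infty$, $c_j(t)$ and $\dot\rho_j(t)$ have a common limit $c_j^+$. For every $\beta>C\nu^{2\alpha/(2\alpha-1)}$,*
$$\lim_{t\to\infty}\Big\|u(t)-\sum_jQ_{c_j^+}(\cdot-\rho_j(t))\Big\|_{L^2(x>\beta t)}=0 .$$

Up to a constant, the lower bound on $\beta$ is the speed of a soliton of $L^2$ norm $\nu$. The theorem also excludes wobbling solitons and all other non-radiating solutions near a soliton.

**Corollary 2.** *Let $u$ be as in Theorem 1 with $N=1$. If $\{u(t,\cdot+r(t)):t\ge0\}$ is precompact in $L^2$ for some function $r$, then $u$ is a soliton.*

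The range $1/2<\alpha\le\alpha_*$ is not covered. The restriction $\alpha>\alpha_*$ enters only through Proposition 4.

### Method

Our virial approach resembles the proof by Kwak–Muñoz–Poblete–Pozo [KMPP] that small solutions of the $abcd$ Boussinesq system decay. They add quadratic corrections to a localized momentum. They read off the sign of its derivative in the smoother "canonical variable" $(1-\partial_x^2)^{-1}u$. This makes a local norm integrable in time, and a localized conservation law then gives decay.

We work around a soliton and borrow their terminology. With $L=D^\alpha+1-2Q$, our canonical variable is $(1-\partial_xL)^{-1}\eta$. This smoothing commutes with the linearized flow. The correction is the linearized energy of the canonical variable. It makes the virial functional nonnegative and keeps it bounded on $L^2$, so the argument closes without the nonlinear energy.

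The second new ingredient is Proposition 4, which proves the required virial positivity without knowing $Q$.

Several other ideas are borrowed:

* the dual variable $L\eta$, from Martel [M];
* the form $M$ below, which appears for $\alpha=1$ in [KM], and the orthogonality condition used with it, as in [CMPS];
* the use of two virial estimates, from [KMM];
* the commutator estimate of Lemma 5, a variant of one in [KMR];
* mass monotonicity between solitons, from [MMT].

**Notation.** We write $\partial=\partial_x$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and inner product of real $L^2$. Set
$$\langle x\rangle=(1+x^2)^{1/2},\qquad\omega(x)=\langle x\rangle^{-3/4},\qquad \|f\|_{\rm loc}^2=\int\langle x\rangle^{-1-\alpha}f^2 .$$
For a weight $\chi$ we write $\chi_R(x)=\chi(x/R)$. The letter $\kappa$ denotes small positive constants.

## 2. A coercivity inequality

We use the following facts from [FL]. The ground state $Q\in H^\infty$ is even, positive and decreasing in $|x|$, and
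$$Q+|xQ'|\lesssim\langle x\rangle^{-1-\alpha}.$$
The operator $L$ has exactly one negative eigenvalue, counted with multiplicity, and $\ker L=\mathbb RQ'$.

Let $\Lambda=\partial_cQ_c|_{c=1}=Q+xQ'/\alpha$. Then
$$LQ=-Q^2,\qquad L\Lambda=-Q,\qquad LQ'=0,\qquad LQ''=2(Q')^2. \tag{2.1}$$
In particular $\Lambda\in H^\infty$. Interpolating on unit intervals between decay and the boundedness of high derivatives gives
$$|\Lambda'|+|Q''|\lesssim_\sigma\langle x\rangle^{-\sigma}\qquad\text{for every }\sigma<1+\alpha. \tag{2.2}$$

Put $m=\int Q^2$ and $k=3\alpha-1$. Then
$$\int Q=m,\qquad \langle\Lambda,Q\rangle=\frac{2\alpha-1}{2\alpha}m,\qquad \int Q^3=\frac{3\alpha}{k}m,\qquad \|D^{\alpha/2}Q\|^2=\frac mk . \tag{2.3}$$
The first identity is the equation for $Q$ at frequency zero. The second is an integration by parts. The third follows from
$$m=-\langle L\Lambda,Q\rangle=\langle\Lambda,Q^2\rangle=\Big(1-\frac1{3\alpha}\Big)\int Q^3 .$$
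The fourth follows by pairing the equation with $Q$.

We use a standard principle twice. Suppose a bounded quadratic form on $H^{\alpha/2}$ is the sum of a coercive form and a weakly continuous one. If it is positive on the nonzero vectors of a closed subspace, then it is coercive on that subspace.

**Lemma 3.** *If $f\perp Q$, then $\langle Lf,f\rangle\ge0$, with equality only for $f\in\mathbb RQ'$. If $f\perp Q'$, then*
$$\langle Lf,f\rangle\ge\kappa\|f\|_{H^{\alpha/2}}^2-C\langle f,Q\rangle^2 .$$

*Proof.* The condition $f\perp Q$ means $\langle Lf,\Lambda\rangle=0$. Since $\langle L\Lambda,\Lambda\rangle<0$ and $L$ has only one negative direction, $\langle Lf,f\rangle\ge0$.

If equality holds, then $f$ minimizes the form on $Q^\perp$, so $Lf\in\mathbb RQ$. Hence $f\in\operatorname{span}(\Lambda,Q')$, and $f\perp Q$ forces $f\in\mathbb RQ'$. Thus $L$ is coercive on $\{Q,Q'\}^\perp$, which gives the last claim. ∎

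Define
$$M(f)=\langle Lf,f\rangle+\alpha\|D^{\alpha/2}f\|^2+2\int(-xQ')f^2 .$$
Formally, $\frac d{dt}\int xv^2=-M(v)$ when $v_t=L\partial v$.

**Proposition 4.** *For $\alpha_*<\alpha<2$ and $f\in H^{\alpha/2}$,*
$$M(f)\ge\kappa\|f\|_{H^{\alpha/2}}^2-C\langle f,\Lambda\rangle^2 .$$

*Proof.* It suffices to show that $M(f)>0$ when $0\neq f\perp\Lambda$. Put $a=\langle f,Q\rangle/m$ and $b=\langle f,Q^2\rangle/m$. We bound each of the three terms of $M$ in terms of $a$ and $b$.

By (2.1) and (2.3), the Gram matrix of $\langle L\cdot,\cdot\rangle$ on $(\Lambda,Q)$ is
$$-m\begin{pmatrix}\frac{2\alpha-1}{2\alpha}&1\\[2pt]1&\frac{3\alpha}k\end{pmatrix},\qquad\text{with determinant }-\frac{m^2}{2k}.$$
So we can write $f=f_0+f_1$, where $f_0\in\operatorname{span}(\Lambda,Q)$ and $f_1$ is $L$-orthogonal to this span. Then $f_1\perp Q$, so $\langle Lf_1,f_1\rangle\ge0$. Since $\langle Lf,\Lambda\rangle=-ma$ and $\langle Lf,Q\rangle=-mb$, inverting the matrix gives
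$$\langle Lf,f\rangle\ge\langle Lf_0,f_0\rangle=m\Big(6\alpha a^2-4kab+\frac{k(2\alpha-1)}\alpha b^2\Big).$$

Since $D^\alpha Q=Q^2-Q$, Cauchy–Schwarz gives
$$\alpha\|D^{\alpha/2}f\|^2\ge\alpha\frac{\langle f,D^\alpha Q\rangle^2}{\|D^{\alpha/2}Q\|^2}=m\,\alpha k(b-a)^2 .$$

Finally, $-xQ'\ge0$ has integral $\int Q=m$, and $f\perp\Lambda$ means $\langle f,-xQ'\rangle=\alpha ma$. Cauchy–Schwarz gives
$$2\int(-xQ')f^2\ge2m\alpha^2a^2 .$$

Adding the three bounds,
$$\frac{M(f)}m\ge5\alpha(\alpha+1)a^2-2k(\alpha+2)ab+\frac{k(\alpha^2+2\alpha-1)}\alpha b^2 .$$
The determinant of this binary form is
$$k\big[5(\alpha+1)(\alpha^2+2\alpha-1)-(3\alpha-1)(\alpha+2)^2\big]=k(2\alpha^3+4\alpha^2-3\alpha-1)>0 .$$
Hence $M(f)>0$ unless $a=b=0$. In that case Lemma 3 gives $M(f)\ge\alpha\|D^{\alpha/2}f\|^2>0$. ∎

## 3. Virial estimates with bounded weights

**Lemma 5.** *Let $\zeta=\omega$ or $\zeta\in C_c^\infty$, and let $\Phi'=\zeta^2$. For $R\ge1$,*
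$$[\Phi_R,\partial D^\alpha]=-\frac{1+\alpha}R\,\zeta_RD^\alpha\zeta_R+E_R,\qquad |\langle E_Rf,g\rangle|\lesssim R^{-1-\alpha}\|\omega_Rf\|\,\|\omega_Rg\| .$$

*Proof.* By scaling we may take $R=1$. The convolution kernel $\mathcal K$ of $D^\alpha$ is a homogeneous distribution of degree $-1-\alpha$, so $x\mathcal K'=-(1+\alpha)\mathcal K$. Therefore $E_1$ has kernel $(1+\alpha)P(x,y)\mathcal K(x-y)$, where
$$P(x,y)=\zeta(x)\zeta(y)-\frac{\Phi(x)-\Phi(y)}{x-y}.$$
The function $P$ is smooth, symmetric and zero on the diagonal, so it is $(x-y)^2$ times a smooth function. Since $\alpha<2$, the distribution $x^2\mathcal K$ is a multiple of the locally integrable function $|x|^{1-\alpha}$. So the kernel of $E_1$ is a function bounded by $C|P(x,y)|\,|x-y|^{-1-\alpha}$.

We have $|\zeta|+|\zeta'|+|\zeta''|\lesssim\omega$. If $|x-y|\le\frac12\max(\langle x\rangle,\langle y\rangle)$, the values of $\omega$ between $x$ and $y$ are comparable, and
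$$|P|\lesssim\min(1,|x-y|^2)\,\omega(x)\omega(y).$$
Otherwise $|x-y|\ge\frac12$ and $\omega(x)\omega(y)\gtrsim|x-y|^{-3/2}$. Since $\Phi$ is bounded, we then have $|P|\lesssim|x-y|^{1/2}\omega(x)\omega(y)$.

Thus the kernel of $\omega^{-1}E_1\omega^{-1}$ is bounded by $C\min(|x-y|^{1-\alpha},|x-y|^{-1/2-\alpha})$. This is integrable in $x-y$, and Young's inequality finishes the proof. ∎

We will use this together with the identity $2\langle\Phi f,\partial D^\alpha f\rangle=\langle[\Phi,\partial D^\alpha]f,f\rangle$.

**Lemma 6.** *Let $\varphi(x)=\int_0^x\omega_B^2$. If $B$ is large enough, then for all $v\in H^\infty$,*
$$2\langle\varphi v,L\partial v\rangle\le-\kappa\|\omega v\|^2+C\langle v,\Lambda\rangle^2 .$$

*Proof.* Put $f=\omega_Bv$. Lemma 5 and integration by parts give
$$-2\langle\varphi v,L\partial v\rangle=(1+\alpha)\|D^{\alpha/2}f\|^2+\|f\|^2-2\int\Big(Q+\frac{\varphi}{\omega_B^2}Q'\Big)f^2+O(B^{-\alpha}\|f\|^2).$$
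Since $\omega$ decreases in $|x|$, we have $|\varphi|/\omega_B^2\ge|x|$. As $\varphi Q'\le0$, the right side is at least $M(f)-CB^{-\alpha}\|f\|^2$.

Next,
$$\langle f,\Lambda\rangle=\langle v,\Lambda\rangle+\langle f,(1-\omega_B^{-1})\Lambda\rangle .$$
Since $\Lambda/\omega\in L^2$, dominated convergence gives $\|(1-\omega_B^{-1})\Lambda\|\to0$ as $B\to\infty$. Now apply Proposition 4 and use $\omega_B\ge\omega$. ∎

We fix this bounded function $\varphi$ from now on.

## 4. The canonical variable and the corrected virial

**Lemma 7.** *For every real $s$, the operator $1-\partial L:H^{s+1+\alpha}\to H^s$ is invertible. Its inverse $T$ commutes with $\partial L$. Moreover $TQ'=Q'$ and $T^*Q=Q$, where $T^*=(1+L\partial)^{-1}$.*

*Proof.* The multiplier $1-\partial(1+D^\alpha)$ is invertible between these spaces, and $f\mapsto\partial(Qf)$ is compact. So it suffices to prove injectivity.

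Suppose $f=\partial Lf$. Then $f\in H^\infty$ by bootstrapping, and
$$\langle f,Q\rangle=-\langle f,LQ'\rangle=0,\qquad \langle Lf,f\rangle=\langle Lf,\partial Lf\rangle=0 .$$
Lemma 3 gives $f\in\mathbb RQ'$, so $f=\partial Lf=0$. The two identities follow from $LQ'=0$. ∎

The next lemma recovers $z$ from its smoothed dual variable $LT^2z$.

**Lemma 8.** *For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $z\in H^\infty$,*
$$\|z\|_{\rm loc}^2\le\varepsilon\|\omega z\|_{H^{\alpha/2}}^2+C_\varepsilon\big(\|\omega LT^2z\|^2+\langle z,Q'\rangle^2\big).$$

*Proof.* The region $|x|>A$ contributes at most $A^{1/2-\alpha}\|\omega z\|^2$ to the left side. Fix $A$ large. The map $\omega z\mapsto z|_{(-A,A)}$ is compact from $H^{\alpha/2}$ to $L^2(-A,A)$. Take an orthonormal basis $(e_i)$ of $L^2(-A,A)$ consisting of test functions. For some finite $J$,
$$\|z\|_{\rm loc}^2\le\varepsilon\|\omega z\|^2_{H^{\alpha/2}}+\sum_{i\le J}\langle z,e_i\rangle^2 .$$

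It remains to bound $\langle z,e\rangle$ for a fixed $e\in C_c^\infty$. Write $e=\tilde e+\gamma Q'$ with $\tilde e\perp Q'$. Choose $\psi_0\in H^\infty$ with $L\psi_0=\tilde e$. Then
$$(1+D^\alpha)\psi_0=2Q\psi_0+\tilde e=O(\langle x\rangle^{-1-\alpha}).$$
The kernel of $(1+D^\alpha)^{-1}$ is integrable and is $O(|x|^{-1-\alpha})$ at infinity [FLS, Appendix C]. Hence $\psi_0=O(\langle x\rangle^{-1-\alpha})$.

Set $\psi=\psi_0+2\partial\tilde e+\partial L\partial\tilde e$. By (2.1), (2.2) and $D^\alpha e''=O(\langle x\rangle^{-1-\alpha})$, we have $\psi/\omega\in L^2$. Also $L\psi=(1+L\partial)^2\tilde e$. Therefore
$$|\langle z,\tilde e\rangle|=|\langle LT^2z,\psi\rangle|\le\|\psi/\omega\|\,\|\omega LT^2z\| . \qquad ∎$$

**Proposition 9.** *For each $\varepsilon>0$ there is a self-adjoint operator $G\ge0$ on $L^2$, bounded from $L^2$ to $H^2$, with the following properties.*

*(a) $GQ'=0$.*

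*(b) For all $z\in H^\infty$,*
$$2\langle Gz,\partial Lz\rangle\le-\|z\|_{\rm loc}^2+\varepsilon\|\omega z\|_{H^{\alpha/2}}^2+C_\varepsilon\big(\langle z,Q\rangle^2+\langle z,Q'\rangle^2\big).$$

*(c) There are Fourier multipliers $G_\pm$, with continuous nonnegative symbols of size $O(\langle\xi\rangle^{-2})$, such that for every $\zeta\in C_c^\infty$ supported in $\{\pm x>0\}$,*
$$\|\zeta_RG-G_\pm\zeta_R\|_{L^2\to H^2}\to0\qquad(R\to\infty).$$

*Proof.* For large constants $K$ and $K'$, define
$$G_0=(T^*)^2L\varphi LT^2+K\,T^*LT+K'\langle\cdot,Q\rangle Q .$$
It maps $L^2$ to $H^2$, and $G_0Q'=0$. With $y=Tz$ and $v=LT^2z$,
$$\langle G_0z,z\rangle=\int\varphi v^2+K\langle Ly,y\rangle+K'\langle z,Q\rangle^2 . \tag{4.1}$$

*Positivity.* Let $y_0$ be the projection of $y$ onto $(Q')^\perp$. Then $v=LTy_0$, so $\|v\|\lesssim\|y_0\|$. Also $\langle y_0,Q\rangle=\langle z,Q\rangle$, so Lemma 3 gives
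$$\langle Ly,y\rangle\ge\kappa\|y_0\|^2-C\langle z,Q\rangle^2 .$$
Thus $G_0\ge0$ if $K$, and then $K'$, are large.

*Derivative.* Replacing $z$ by $\partial Lz$ replaces $y$ by $\partial Ly$ and $v$ by $L\partial v$. The last two terms of (4.1) have zero derivative in this direction. Moreover
$$\langle v,\Lambda\rangle=-\langle T^2z,Q\rangle=-\langle z,Q\rangle .$$
Lemma 6 therefore gives
$$2\langle G_0z,\partial Lz\rangle\le-\kappa\|\omega LT^2z\|^2+C\langle z,Q\rangle^2 .$$
By Lemma 8, a large multiple $G$ of $G_0$ satisfies (b).

*Limits at infinity.* Say that a bounded operator $A:H^s\to H^{s'}$ has limits $A_\pm$ if these are Fourier multipliers, bounded between the same spaces, and $\zeta_RA-A_\pm\zeta_R\to0$ in operator norm for all $\zeta$ as in (c). We have
$$\zeta_RAB-A_\pm B_\pm\zeta_R=(\zeta_RA-A_\pm\zeta_R)B+A_\pm(\zeta_RB-B_\pm\zeta_R),$$
$$\zeta_RA^{-1}-A_\pm^{-1}\zeta_R=-A_\pm^{-1}(\zeta_RA-A_\pm\zeta_R)A^{-1}.$$
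So limits pass to products, and to inverses when $A$ and $A_\pm$ are invertible.

Multiplication by $Q$ and the operator $\langle\cdot,Q\rangle Q$ have limits $0$. Multiplication by $\varphi$ has limits $\varphi(\pm\infty)$. The operators $\partial$ and $D^\alpha$ are their own limits. For $D^\alpha$, the inequality $\big||\xi+\tau|^\alpha-|\xi|^\alpha\big|\lesssim|\tau|^{1/2}\langle\tau\rangle^2\langle\xi\rangle^\alpha$ gives
$$\|[\zeta_R,D^\alpha]\|_{H^{s+\alpha}\to H^s}\lesssim\int|\hat\zeta(\tau)|\,|\tau/R|^{1/2}\langle\tau\rangle^{|s|+2}\,d\tau\to0 .$$

Hence $G_0$ has limits with symbols
$$g\,\big(K+\varphi(\pm\infty)\,g\big),\qquad g(\xi)=\frac{1+|\xi|^\alpha}{1+\xi^2(1+|\xi|^\alpha)^2}.$$
These are nonnegative for large $K$. ∎

## 5. Nonlinear estimates

In this section $u\in C([0,t_1];H^\infty)$ solves (1.1). We assume that there are $C^1$ parameters $c_j$ and $\rho_1<\dots<\rho_N$ such that, with
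$$S_j=Q_{c_j}(\cdot-\rho_j),\qquad S=\sum_jS_j,\qquad\eta=u-S,\qquad d=\min_j(\rho_{j+1}-\rho_j),$$
the following hold on $[0,t_1]$ for a small $\delta$:
$$\langle\eta,S_j\rangle=\langle\eta,\partial S_j\rangle=0\quad\text{for all }j, \tag{5.1}$$
$$\|\eta\|+\sum_j|c_j-c_j^0|+d^{-1}\le\delta . \tag{5.2}$$
Constants may depend on $\alpha$ and the $c_j^0$, but not on $u$, $t_1$ or $\delta$. Define
$$\eta_j=\eta(\cdot+\rho_j),\qquad w=\sum_j\langle x-\rho_j\rangle^{-1-\alpha},\qquad n^2=\int w\eta^2,\qquad q=d^{-1-\alpha},$$
$$Z_j=\int_0^{t_1}\|\eta_j\|_{\rm loc}^2\,dt,\qquad \mathcal E=\|\eta(0)\|^2+\int_0^{t_1}q^2\,dt,\qquad X=\mathcal E+\sum_jZ_j .$$
If $N=1$, then $d=\infty$ and $q=0$. Our goal is the estimate $X\lesssim\mathcal E$.

### 5.1. Modulation

Put $a_j=\dot\rho_j-c_j$ and $\Lambda_j=\partial_cQ_c|_{c=c_j}(\cdot-\rho_j)$. Then
$$\eta_t=\partial(D^\alpha\eta-2S\eta-\eta^2)+h,\qquad h=\sum_j(a_j\partial S_j-\dot c_j\Lambda_j)-\partial\sum_{i\ne j}S_iS_j . \tag{5.3}$$
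Let $\mathcal N_j=2(S-S_j)\eta+\eta^2$. Differentiating (5.1) and using the rescaled identities (2.1) gives
$$\begin{aligned}\langle h,S_j\rangle+\dot c_j\langle\eta,\Lambda_j\rangle&=-\langle\mathcal N_j,\partial S_j\rangle,\\ \langle h,\partial S_j\rangle+\dot c_j\langle\eta,\partial\Lambda_j\rangle-a_j\langle\eta,\partial^2S_j\rangle&=2\langle\eta,(\partial S_j)^2\rangle-\langle\mathcal N_j,\partial^2S_j\rangle .\end{aligned} \tag{5.4}$$

For $i\ne j$ we have $\langle x-\rho_i\rangle^{-1-\alpha}\langle x-\rho_j\rangle^{-1-\alpha}\lesssim qw$. Together with (2.2), this shows that the right sides of (5.4) are $O(n^2+qn)$ and $O(n)$, respectively. By parity, it also gives
$$\langle h,S_j\rangle=-\dot c_j\langle\Lambda_j,S_j\rangle+O\big(q(1+|a|+|\dot c|)\big),$$
$$\langle h,\partial S_j\rangle=a_j\|\partial S_j\|^2+O\big(q(1+|a|+|\dot c|)\big).$$
By (2.3), $\langle\Lambda_j,S_j\rangle\gtrsim1$. So (5.4) is a uniformly invertible linear system for $(a,\dot c)$, and
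$$|a_j|\lesssim n+q,\qquad|\dot c_j|\lesssim n^2+q,\qquad|h|\lesssim(n+q)w . \tag{5.5}$$
In particular $\frac d{dt}\|\eta\|^2=-2\int S_x\eta^2+2\langle h,\eta\rangle\lesssim n^2+q^2$. Hence
$$\sup_{[0,t_1]}\|\eta\|^2\lesssim X. \tag{5.6}$$

### 5.2. Localized mass

**Lemma 10.** *Let $\zeta$ be as in Lemma 5, $\Phi(x)=\int_{-\infty}^x\zeta^2$, $R\ge1$ and $b\in C^1([0,t_1])$. Let a tilde denote evaluation at $(x-b(t))/R$, and put $p=2\alpha/(2\alpha-1)$. Then*
$$\begin{aligned}\frac d{dt}\int\tilde\Phi\eta^2&+\frac1R\Big(\|D^{\alpha/2}(\tilde\zeta\eta)\|^2+\big(\dot b-C_0\|\eta\|^p\big)\|\tilde\zeta\eta\|^2\Big)\\&\le C_0R^{-1-\alpha}\|\tilde\omega\eta\|^2+C_0(n+q)\Big(\int(\tilde\Phi+\tilde\zeta^2)^2w\eta^2\Big)^{1/2},\end{aligned}$$
*where $C_0$ does not depend on $R$ or $b$.*

*Proof.* By (5.3), the derivative equals
$$-\frac{\dot b}R\|\tilde\zeta\eta\|^2+\langle[\tilde\Phi,\partial D^\alpha]\eta,\eta\rangle+\frac4{3R}\int\tilde\zeta^2\eta^3+2\int\Big(\frac{\tilde\zeta^2}RS-\tilde\Phi S_x\Big)\eta^2+2\langle\tilde\Phi\eta,h\rangle .$$
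Apply Lemma 5 to the commutator. Bound the last two terms by Cauchy–Schwarz, using $S+|S_x|\lesssim w$ and (5.5). For the cubic term put $f=\tilde\zeta\eta$. The Gagliardo–Nirenberg and Young inequalities give
$$\frac43\|\eta\|\,\|f\|_{L^4}^2\le C\|\eta\|\,\|D^{\alpha/2}f\|^{1/\alpha}\|f\|^{2-1/\alpha}\le\alpha\|D^{\alpha/2}f\|^2+C_0\|\eta\|^p\|f\|^2 . \qquad ∎$$

We apply the lemma twice with $b=\rho_j$, noting that $\dot\rho_j\ge c_1^0/2$.

First take $\zeta=\omega$. There is $R_0$ such that, for $R\ge R_0$, the term $C_0R^{-1-\alpha}\|\tilde\omega\eta\|^2$ is absorbed by the left side. Integrating gives, uniformly in $R\ge R_0$,
$$\frac1R\int_0^{t_1}\|\omega_R\eta_j\|^2dt\lesssim X,\qquad\int_0^{t_1}\|\omega\eta_j\|_{H^{\alpha/2}}^2dt\lesssim X . \tag{5.7}$$
The second bound uses $R=R_0$ and $\omega/\omega_{R_0}\in W^{1,\infty}$. We also record that
$$\int_{|x|>R}\langle x\rangle^{-1-\alpha}\eta_j^2\lesssim R^{-1-\alpha}\|\omega_R\eta_j\|^2 . \tag{5.8}$$

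Next fix $\zeta^+\in C_c^\infty(1,2)$ with $\|\zeta^+\|=1$, and take $\zeta=\zeta^+$. Now $\tilde\Phi$ and $\tilde\zeta$ are supported in $x\ge\rho_j+R$. There $x-\rho_i\ge x-\rho_j$ for $i\le j$. By (5.8),
$$\int(\tilde\Phi+\tilde\zeta^2)^2w\eta^2\lesssim R^{-1-\alpha}\|\omega_R\eta_j\|^2+\sum_{i>j}\|\eta_i\|_{\rm loc}^2 .$$
Put $Z_{>j}=\sum_{i>j}Z_i$. Integrating in time and using (5.7), we get for $R\ge R_0$
$$\frac1R\int_0^{t_1}\|\zeta_R^+\eta_j\|^2dt\lesssim\mathcal E+R^{-\alpha/2}X+(XZ_{>j})^{1/2}. \tag{5.9}$$
This bounds the mass that reaches the $j$-th soliton from the right.

### 5.3. The main estimate

**Proposition 11.** *For every $\varepsilon>0$ there are $\delta_\varepsilon,C_\varepsilon>0$ such that, if $\delta\le\delta_\varepsilon$, then for each $j$,*
$$Z_j\le\varepsilon X+C_\varepsilon(\mathcal E+Z_{>j}).$$

*Proof.* Fix $j$. The scaling $u\mapsto\lambda^\alpha u(\lambda^{1+\alpha}t,\lambda x)$ preserves (1.1) and (5.1). For fixed $\lambda$ it changes $\delta$, $\mathcal E$ and the $Z_i$ by bounded factors. So we may assume $c_j^0=1$.

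Put $\zeta^-(x)=\zeta^+(-x)$ and
$$\theta(x)=\int_{-\infty}^x\big((\zeta^-)^2-(\zeta^+)^2\big).$$
Then $0\le\theta\le1$, $\theta=1$ on $[-1,1]$, and $\theta$ is supported in $[-2,2]$. Let $G$ be given by Proposition 9. For $R\ge R_0$ set
$$z=\theta_R\eta_j,\qquad F=\langle Gz,z\rangle\ge0,\qquad Y=R^{-1/2}\|\omega_R\eta_j\| .$$
Then $\|z\|+\|\zeta_R^\pm\eta_j\|\lesssim R^{1/2}Y$. By (5.7), $\int Y^2dt\lesssim X$ uniformly in $R$. Below, $o(1)$ denotes a quantity depending only on $\varepsilon$ and $R$ that tends to $0$ as $R\to\infty$ with $\varepsilon$ fixed.

By (5.3), $\partial_t\eta_j=\partial L\eta_j+a_jQ'+r$, where
$$r=\partial\Big((\dot\rho_j-1)\eta_j-2\big(S(\cdot+\rho_j)-Q\big)\eta_j-\eta_j^2\Big)+h(\cdot+\rho_j)-a_jQ' .$$
Since $GQ'=0$,
$$\dot F=2\langle Gz,\partial Lz\rangle+2\langle Gz,[\theta_R,\partial L]\eta_j\rangle+2a_j\langle Gz,(\theta_R-1)Q'\rangle+2\langle Gz,\theta_Rr\rangle .$$
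Call these terms $F_1,\dots,F_4$.

*The virial term.* By (5.8), $\|\eta_j\|^2_{\rm loc}\le\|z\|^2_{\rm loc}+CR^{-\alpha}Y^2$. By (5.1),
$$\langle z,Q\rangle=\langle\eta_j,(\theta_R-1)Q\rangle+\langle\eta_j,Q-Q_{c_j}\rangle=O(R^{-\alpha/2}Y+\delta n).$$
The same bound holds for $\langle z,Q'\rangle$, using (2.2). Multiplication by $\theta_R$ is uniformly bounded on $H^{\alpha/2}$. So Proposition 9(b) gives
$$F_1\le-\|\eta_j\|_{\rm loc}^2+C\varepsilon\|\omega\eta_j\|_{H^{\alpha/2}}^2+o(1)Y^2+C_\varepsilon\delta n^2 .$$

*The flux term.* Let $\Gamma=1+(1+\alpha)D^\alpha$. We have $[\theta_R,\partial]=-(\theta_R)'$, and the potential contributes $2(\theta_R)'Q$ to the commutator. Hence Lemma 5 gives
$$[\theta_R,\partial L]=\frac1R\big(\zeta_R^+\Gamma\zeta_R^+-\zeta_R^-\Gamma\zeta_R^-\big)+E,\qquad\|E\eta_j\|\lesssim R^{-1-\alpha}\|\omega_R\eta_j\| .$$
Put $f_\pm=\zeta_R^\pm\eta_j$. Since $\Gamma:H^2\to L^2$ is bounded, Proposition 9(c) gives
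$$F_2=\frac2R\langle\Gamma G_+\theta_Rf_+,f_+\rangle-\frac2R\langle\Gamma G_-\theta_Rf_-,f_-\rangle+o(1)Y^2 .$$

The symbol of $\Gamma G_-$ is continuous, nonnegative and vanishes at infinity. It follows that
$$\|[\Gamma G_-,\sqrt{\theta_R}]\|_{L^2\to L^2}\to0 .$$
Indeed, for a Schwartz symbol this follows from Young's inequality and the uniform continuity of $\sqrt\theta$. The general case follows by uniform approximation of the symbol. Therefore
$$\langle\Gamma G_-\theta_Rf_-,f_-\rangle\ge\langle\Gamma G_-\sqrt{\theta_R}f_-,\sqrt{\theta_R}f_-\rangle-o(1)\|f_-\|^2\ge-o(1)RY^2 .$$
So the flux through the left edge has a favorable sign, and
$$F_2\le\frac{C_\varepsilon}R\|\zeta_R^+\eta_j\|^2+o(1)Y^2 .$$

*The remaining terms.* Since $\|(\theta_R-1)Q'\|\lesssim R^{-3/2-\alpha}$, (5.5) gives
$$|F_3|\le o(1)(n^2+q^2+Y^2).$$

By (5.2) and (5.5), the expression differentiated in the definition of $r$ has $L^1(-2R,2R)$ norm at most $C_R\delta n$. On the same interval,
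$$|h(\cdot+\rho_j)-a_jQ'|\le C_R(\delta n+q).$$
Since $G$ maps $L^2$ into $H^2\subset W^{1,\infty}$, an integration by parts gives
$$|F_4|\le C_{\varepsilon,R}(\delta n+q)Y\le\varepsilon Y^2+C'_{\varepsilon,R}(\delta n^2+q^2).$$

*Conclusion.* Integrate over $[0,t_1]$. Use $F(t_1)\ge0$ and $F(0)\le C_\varepsilon\mathcal E$, together with (5.7) and (5.9). This gives
$$Z_j\le\big(C\varepsilon+o(1)+C_{\varepsilon,R}\delta\big)X+C_{\varepsilon,R}\mathcal E+C_\varepsilon(XZ_{>j})^{1/2},$$
with $C$ independent of $\varepsilon$ and $R$. Choose $R$ large and then $\delta$ small. Apply Young's inequality to the last term and rename $\varepsilon$. ∎

Since $Z_{>N}=0$, downward induction on $j$ shows that, for every $\varepsilon>0$, we have $Z_j\le\varepsilon X+C_\varepsilon\mathcal E$ once $\delta$ is small enough. At each step, the bounds for $i>j$ are used with a parameter much smaller than $\varepsilon/C_\varepsilon$. Taking $\varepsilon=1/(2N)$ and summing over $j$, we find a fixed $\delta>0$ for which (5.1) and (5.2) imply
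$$X\lesssim\mathcal E . \tag{5.10}$$

## 6. Proofs of the main results

### Theorem 1(i) and (ii) for smooth solutions

Regard (5.1) as equations for $(c,\rho)$. At $\eta=0$ their Jacobian is, up to $O(q)$, diagonal with nonzero entries $-\langle\Lambda_j,S_j\rangle$ and $\|\partial S_j\|^2$. So the implicit function theorem applies in $L^2$, uniformly for large separations. It gives $C^1$ parameters satisfying (5.1), with
$$\|\eta(0)\|+\sum_j\big(|c_j(0)-c_j^0|+|\rho_j(0)-x_j|\big)\lesssim\nu .$$
They can be continued as long as (5.2) holds.

Suppose (5.2) holds on $[0,t_1]$. By (5.5), $\dot\rho_{j+1}-\dot\rho_j\ge\kappa$, so $d(t)\ge\ell/2+\kappa t$. Hence $\int q\,dt\lesssim\nu$ and $\mathcal E\lesssim\nu^2$. Now (5.5), (5.6), (5.7) and (5.10) give
$$\sup_{[0,t_1]}\|\eta\|^2+\sum_j\int_0^{t_1}\|\omega\eta_j\|^2_{H^{\alpha/2}}dt\lesssim\nu^2,\qquad\int_0^{t_1}|\dot c_j|\,dt\lesssim\nu . \tag{6.1}$$
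For small $\nu_0$ these bounds strictly improve (5.2). By continuity they hold on the whole interval of existence. With (5.5), this proves (i) and (ii).

### Admissible solutions

Choose smooth solutions $u^{(i)}$ on $[0,i]$ with $\sup_{[0,i]}\|u^{(i)}-u\|\to0$. Their parameters are uniformly Lipschitz, so a subsequence converges locally uniformly. Then $\eta^{(i)}\to\eta$ in $L^2$, locally uniformly in time.

The coefficients of the system (5.4) are continuous in $(\eta,c,\rho)\in L^2\times\mathbb R^{2N}$. So the derivatives of the parameters also converge locally uniformly, and the limiting parameters are $C^1$. The bounds (5.5) and (6.1) pass to the limit, by lower semicontinuity for the $H^{\alpha/2}$ norm. This proves (i) and (ii). The same argument applies to limits of smooth solutions on a bounded time interval.

### Theorem 1(iii)

Since $\dot c_j\in L^1(0,\infty)$, the limit $c_j^+$ exists.

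Let $\beta>C\nu^p$ with $C$ large. Then $C_0\|\eta^{(i)}\|^p\le\beta/4$ for large $i$. Choose $R\ge1$ with $C_0R^{-\alpha}\le\beta/4$. Apply Lemma 10 to $u^{(i)}$ with $\zeta=\omega$ and $b(t)=x_0+\beta t/2$, integrate in time, and let $i\to\infty$. The function
$$I(t)=\int\Phi\Big(\frac{x-x_0-\beta t/2}R\Big)\eta^2(t,x)\,dx$$
then satisfies
$$I(t)\le I(t_0)+C\int_{t_0}^\infty(n^2+q^2)\,dt'\qquad(t\ge t_0),$$
with $C$ independent of $x_0$ and $t_0$.

For large $t$, the weight is at least $\Phi(0)>0$ on $\{x>\beta t\}$. Hence
$$\Phi(0)\limsup_{t\to\infty}\|\eta(t)\|_{L^2(x>\beta t)}^2\le I(t_0)+C\int_{t_0}^\infty(n^2+q^2)\,dt' .$$
Let $x_0\to+\infty$, so that $I(t_0)\to0$, and then let $t_0\to\infty$. This gives $\|\eta(t)\|_{L^2(x>\beta t)}\to0$. Since $Q_{c_j(t)}\to Q_{c_j^+}$ in $L^2$, the stated convergence follows.

For small $\nu_0$ we may take $\beta=c_1^0/2$, and then $\rho_j(t)-\beta t\to\infty$. Thus $n(t)\to0$, and (5.5) gives $\dot\rho_j\to c_j^+$. ∎

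### Corollary 2

By (i), $u(t)$ has a fixed positive amount of mass within distance $1$ of $\rho(t)$. Precompactness therefore forces $r-\rho$ to be bounded. Together with (iii), it gives
$$\mu(t):=\|u(t)-Q_{c^+}(\cdot-\rho(t))\|\to0 .$$

The function $u(t_1-t,-x)$ is a limit of smooth solutions on $[0,t_1]$. For large $t_1$, apply (i) to it with reference speed $c^+$. This yields
$$\inf_y\|u(0)-Q_{c^+}(\cdot-y)\|\lesssim\mu(t_1).$$
Letting $t_1\to\infty$ shows that $u(0)$ is a translate of $Q_{c^+}$. Then (i) with $\nu=0$ shows that $u$ is the corresponding soliton. ∎

## References

[A] J. Angulo Pava, *Stability properties of solitary waves for fractional KdV and BBM equations*, Nonlinearity 31 (2018).

[AMV] M. A. Alejo, C. Muñoz, L. Vega, *The Gardner equation and the $L^2$-stability of the $N$-soliton solution of the Korteweg–de Vries equation*, Trans. Amer. Math. Soc. 365 (2013).

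[BKV] R. Badreddine, R. Killip, M. Vişan, *Asymptotic stability of Benjamin–Ono multisolitons in $L^2(\mathbb R)$*, arXiv:2606.12951.

[CMPS] R. Côte, C. Muñoz, D. Pilod, G. Simpson, *Asymptotic stability of high-dimensional Zakharov–Kuznetsov solitons*, Arch. Ration. Mech. Anal. 220 (2016).

[E] A. Eychenne, *Asymptotic $N$-soliton-like solutions of the fractional Korteweg–de Vries equation*, Rev. Mat. Iberoam. 39 (2023).

[FL] R. Frank, E. Lenzmann, *Uniqueness of non-linear ground states for fractional Laplacians in $\mathbb R$*, Acta Math. 210 (2013); arXiv:1009.4042.

[FLS] R. Frank, E. Lenzmann, L. Silvestre, *Uniqueness of radial solutions for the fractional Laplacian*, Comm. Pure Appl. Math. 69 (2016).

[HIKK] S. Herr, A. Ionescu, C. Kenig, H. Koch, *A para-differential renormalization technique for nonlinear dispersive equations*, Comm. Partial Differential Equations 35 (2010).

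[IK] A. Ionescu, C. Kenig, *Global well-posedness of the Benjamin–Ono equation in low-regularity spaces*, J. Amer. Math. Soc. 20 (2007).

[KM] C. Kenig, Y. Martel, *Asymptotic stability of solitons for the Benjamin–Ono equation*, Rev. Mat. Iberoam. 25 (2009).

[KMM] M. Kowalczyk, Y. Martel, C. Muñoz, *Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes*, J. Eur. Math. Soc. 24 (2022).

[KMPP] C. Kwak, C. Muñoz, F. Poblete, J. C. Pozo, *The scattering problem for the ABCD Boussinesq system in the energy space*, arXiv (2017); published version in J. Math. Pures Appl. 127 (2019).

[KMR] C. Kenig, Y. Martel, L. Robbiano, *Local well-posedness and blow-up in the energy space for a class of $L^2$ critical dispersion generalized Benjamin–Ono equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 28 (2011).

[LPS] F. Linares, D. Pilod, J.-C. Saut, *Remarks on the orbital stability of ground state solutions of fKdV and related equations*, Adv. Differential Equations 20 (2015).

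[M] Y. Martel, *Linear problems related to asymptotic stability of solitons of the generalized KdV equations*, SIAM J. Math. Anal. 38 (2006).

[MM] Y. Martel, F. Merle, *Asymptotic stability of solitons for subcritical generalized KdV equations*, Arch. Ration. Mech. Anal. 157 (2001).

[MMT] Y. Martel, F. Merle, T.-P. Tsai, *Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations*, Comm. Math. Phys. 231 (2002).

[MPV] L. Molinet, D. Pilod, S. Vento, *Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation*, arXiv:2506.17801.

[MT] T. Mizumachi, N. Tzvetkov, *$L^2$-stability of solitary waves for the KdV equation via Pego and Weinstein's method*, RIMS Kôkyûroku Bessatsu B49 (2014).

[MV] F. Merle, L. Vega, *$L^2$ stability of solitons for KdV equation*, Int. Math. Res. Not. (2003).

[PW] R. Pego, M. Weinstein, *Asymptotic stability of solitary waves*, Comm. Math. Phys. 164 (1994).

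[W] M. Weinstein, *Existence and dynamic stability of solitary wave solutions of equations arising in long wave propagation*, Comm. Partial Differential Equations 12 (1987).
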